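\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Flat connections and an undecidable problem\\
for smooth definite $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an integral homology $3$-sphere $Y$ for which no algorithm can
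decide whether a given knot in $Y$ bounds a smooth disk in some negative
definite $4$-manifold $W$ with $\partial W=Y$ and $H_1(W;\Z/2)=0$. In the
topological category the answer is always yes. The proof uses instantons to
force flat unitary connections of arbitrarily large rank to extend over every
such $W$.
\end{abstract}

\section{Introduction}

Fr\o yshov's inequality for the $h$-invariant \cite{Fr2} constrains the smooth
definite $4$-manifolds bounded by a homology sphere and, through surgery, the
surfaces bounded by a knot. Many further constraints of this kind have since
been found \cite{OSz,Da,NST}, and one would like to have a complete list. We
show that, for disks in definite $4$-manifolds, no complete criterion can be
computable.

Unless otherwise stated, manifolds are smooth, compact, connected and
oriented. A {\em definite filling} of a closed $3$-manifold $Y$ is a
$4$-manifold $W$ with
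\[\partial W=Y,\qquad b_2^-(W)=b_2(W),\qquad H_1(W,Y;\Z/2)=0.\]
When $Y$ is a homology sphere the last condition reads $H_1(W;\Z/2)=0$.

\begin{thm}\label{main}
There is an integral homology $3$-sphere $Y$ with the following property.
No algorithm can decide, given a knot $\gamma\subset Y$, whether $\gamma$
bounds a smoothly embedded disk in some definite filling of $Y$.
\end{thm}

Knots are given as polygonal curves with respect to a fixed triangulation of
$Y$. The theorem remains true if one admits only fillings with
$H_1(W;\Z)=0$.

The problem can also be stated without mentioning disks. Let $Y_{\gamma,n}$
denote the result of $n$ surgery on $\gamma$.

\begin{cor}\label{surgery}
For the same $Y$, no algorithm can decide whether $Y_{\gamma,n}$ has a
definite filling for some integer $n>0$, or whether it has one for all
sufficiently large $n$.
\end{cor}

Indeed, both conditions are equivalent to the one in the theorem. Suppose
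$n>0$ and $W'$ is a definite filling of $Y_{\gamma,n}$. Glue to $W'$ the trace
of the surgery with its orientation reversed. The result $W$ is negative
definite, $H_1(W)=H_1(W',Y_{\gamma,n})$, and $\gamma$ bounds a disk in $W$.
Conversely, suppose $\gamma$ bounds a disk in a definite filling $W$. Blow up
$k\ge1$ points on the disk and remove a neighbourhood of its proper transform.
This leaves a negative definite manifold with the same first homology as $W$.
Its boundary is $Y_{\gamma,n_0+k}$, where $n_0$ does not depend on $k$.

These are statements about smooth structures. By work of Boyer and Edmonds,
every rational homology sphere bounds a simply connected, negative definite
topological $4$-manifold (see \cite{CP}), so the topological versions of our
questions always have the answer yes. The same is true smoothly for $Y=S^3$,
where Owens and Strle \cite{OSt} studied the slope at which surgeries begin to
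bound.

Undecidable problems about $4$-manifolds go back to Markov \cite{Ma}; for
recent examples see \cite{DKLR,KLR}. There the input is a $4$-manifold, into
whose fundamental group a hard problem has been built. In
Theorem~\ref{main} the input is $3$-dimensional and the $4$-manifold is
unknown, so one needs information about the fundamental groups of all
fillings at once.

The first information of this kind was Taubes' theorem \cite{Ta} that the
connected sum of the Poincar\'e sphere and its reverse bounds no simply
connected definite manifold. Daemi \cite{Da} and Nozaki, Sato and Taniguchi
\cite{NST} gave general conditions under which some non-trivial $\SU(2)$
representation must extend over a definite cobordism. These results are the
closest to ours, and we start from their mechanism. They cannot suffice,
since the existence of a representation of bounded rank with prescribed
algebraic properties is decidable. The new ingredient is
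Theorem~\ref{ext} below, which passes from a few $\SU(2)$ representations to
whole families of $\U(N)$ representations, for all $N$.

Two questions are left open. Our arguments are mod~$2$, and we have not
removed the hypothesis on $H_1(W;\Z/2)$. Nor do we know whether the existence
of a definite filling of a single given $3$-manifold is decidable. If it is,
then by Corollary~\ref{surgery} the least $n>0$ for which $Y_{\gamma,n}$ has a
definite filling, when there is one, is bounded by no computable function of
$\gamma$.

\tableofcontents

\section{The general extension theorem}\label{sec:general}

All representations in this paper are unitary and finite dimensional.

\begin{defn}
A $4$-manifold $W_0$ is {\em totally definite} if it is built from $B^4$ by
attaching $1$-handles and $2$-handles, and if the intersection form on
$H_2(W_0;V)$ is negative definite for every representation $V$ of
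$\pi_1(W_0)$.
\end{defn}

Such a manifold is a definite filling of $Y=\partial W_0$, and
$\pi_1(Y)\to\pi_1(W_0)$ is onto. We regard representations of $\pi_1(W_0)$
also as representations of $\pi_1(Y)$.

\begin{thm}\label{ext}
Let $W_0$ be totally definite and let $W$ be any definite filling of
$Y=\partial W_0$. There is a class of representations of $\pi_1(W_0)$, called
{\em odd for $W$}, with the following properties.
\begin{description}
\item[(i)] If $\rho$ is odd then its pull-back to $\pi_1(Y)$ extends to a
representation of $\pi_1(W)$.
\item[(ii)] If $\rho_t$, $0\le t\le1$, is a smooth path of representations,
then $\rho_0$ is odd if and only if $\rho_1$ is odd.
\item[(iii)] $\rho\oplus\rho'$ is odd if and only if both $\rho$ and $\rho'$
are odd.
\item[(iv)] The trivial representation is odd.
\end{description}
\end{thm}

The definition of ``odd'' is given in Section~\ref{sec:moduli}. It refers to
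the mod~$2$ degree of the anti-self-duality equation in charge zero. The idea
of extending unitary representations by a degree argument is due to
Gerstenhaber and Rothaus \cite{GR}. Their theorem applies to homology
cobordisms without $3$-handles, see \cite{Go,DLVW}. In Theorem~\ref{ext}
nothing is assumed about the handles of $W$. Moduli spaces of charge zero
were used to study cobordisms by Ruberman \cite{Ru}, among others.

Here is an illustration, which will not be needed later.

\begin{cor}
Let $X$ be a closed definite $4$-manifold with no $2$-torsion in
$H_1(X;\Z)$, and let $g_1,\dots,g_n\in\pi_1(X)$ represent a basis for
$H_1(X;\Z)$ modulo torsion. Then for all $U_1,\dots,U_n\in\U(N)$ there is a
homomorphism $\pi_1(X)\to\U(N)$ taking each $g_i$ to $U_i$.
\end{cor}

\begin{proof}
Orient $X$ to be negative definite. Removing a neighbourhood of a wedge of
circles representing the $g_i$ gives a definite filling $W$ of
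$\#^n(S^1\times S^2)$ with $\pi_1(W)=\pi_1(X)$. Take
$W_0=\natural^n(S^1\times B^3)$. Its space of $\U(N)$ representations is
$\U(N)^n$, which is connected, so every representation is odd.
\end{proof}

On a homology sphere the trivial representation cannot be deformed, and we
need another source of odd representations. Let $S=\Sigma(2,3,5)$ and let
$\Pi=\pi_1(S)$, the binary icosahedral group. For an $\SU(2)$ representation
$\rho$ we write $\ad\rho$ for the adjoint representation on $\R^3$.

\begin{prop}\label{seed}
There is a faithful representation $\alpha:\Pi\to\SU(2)$ for which the
following holds. Let $W_0$ be a totally definite manifold, bounded by a
homology sphere $Y$, and embedded with its orientation in the interior of
\[X=([0,1]\times S)\,\#\,k\cpb.\]
Let $C$ be the closure of $X\setminus W_0$. Suppose that
$\pi_1(C)\to\pi_1(X)=\Pi$ is an isomorphism, that $\phi:\pi_1(W_0)\to\Pi$ is
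onto, and that $\rho=\alpha\circ\phi$ satisfies $H^1(W_0;\ad\rho)=0$. Then
$\rho$ is odd for every definite filling of $Y$.
\end{prop}

\section{Outline of proof}

Slobodskoi found a finitely presented group $Q$ in which no algorithm
separates the trivial words from those that survive in a finite quotient.
From $Q$ we build a perfect group $G$, together with an element $w_u\in G$
for each word $u$ in the generators of $Q$. We realize $G$ as the
fundamental group of a totally definite manifold $W_0$ bounded by a homology
sphere $Y$, and represent $w_u$ by a knot $\gamma_u\subset Y$.

If $u=1$ in $Q$ then $w_u=1$. Thus $\gamma_u$ bounds an immersed disk in
$W_0$, and an embedded one after blowing up.

Suppose instead that $u$ survives in a finite quotient, and let $W$ be any
definite filling of $Y$. The group $G$ maps onto $\Pi*\Pi$, and hence onto
$\Pi$ in three ways: one can kill either factor, or identify the two.
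Composing with $\alpha$ gives representations $\alpha_1,\alpha_2$ and
$\alpha_0$. Proposition~\ref{seed} shows that $\alpha_1$ and $\alpha_2$ are
odd for $W$. Since $\alpha_1\oplus\alpha_2$ deforms to
$\alpha_0\oplus1\oplus1$, so is $\alpha_0$. For a suitable $N$, depending on
the finite quotient, we then deform $\alpha_0^{\oplus N}$ to a representation
which does not kill $w_u$. This representation extends over $W$, so
$\gamma_u$ is not null-homotopic in $W$.

Sections~\ref{sec:moduli}--\ref{sec:red} contain the proof of
Theorem~\ref{ext}, and Section~\ref{sec:poincare} that of
Proposition~\ref{seed}. The group $G$ and the manifold $W_0$ are constructed
in Sections~\ref{sec:group} and~\ref{sec:manifold}.

\section{Moduli spaces of charge zero}\label{sec:moduli}

\subsection{The mod 2 degree}

Let $s$ be a smooth section of a Hilbert bundle $\cE$ over a Hilbert manifold
$\cB$. We call $s$ {\em admissible} if $s\inv(0)$ is compact and the derivative
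of $s$ at each zero is Fredholm of index~$0$. In that case choose sections
$e_1,\dots,e_r$ which span the cokernel at every zero. Near
$s\inv(0)\times\{0\}$ the set
\[M=\{(x,\lambda)\in\cB\times\R^r\mid s(x)+\textstyle\sum_i\lambda_ie_i(x)=0\}\]
is an $r$-dimensional manifold. Fix a compact neighbourhood of
$s\inv(0)\times\{0\}$ in this manifold. The number of its points lying over a
small regular value of $\lambda$ defines $\deg(s)\in\Z/2$.

This is the usual Euler number, see for instance \cite{CMS}. It is independent
of the choices, and vanishes if $s$ has no zeros. It is invariant under
homotopies through admissible sections whose total zero set is compact. We
need the following version of a familiar fact from Smith theory.

\begin{lemma}\label{smith}
Let $s$ be admissible and equivariant for a smooth involution $\tau$ of
$\cE\to\cB$. Suppose the induced section $s^\tau$ of $\cE^\tau\to\cB^\tau$ has
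index~$0$ at each zero. Then $\deg(s)=\deg(s^\tau)$.
\end{lemma}

\begin{proof}
Use the sections $\tau e_i$ along with the $e_i$. The parameter space then
carries an involution, with eigenspaces $\Lambda^\pm$, and
$\lambda:M\to\Lambda^+\oplus\Lambda^-$ is equivariant. Its restriction
$M^\tau\to\Lambda^+$ computes $\deg(s^\tau)$. By the assumptions on the
indices, $\dim M^\tau=\dim\Lambda^+$ and the normal bundle of $M^\tau$ has
rank $\dim\Lambda^-$.

Make three small equivariant perturbations of the map $\lambda$. First make
$M^\tau\to\Lambda^+$ transverse to $0$. Next, at each of its finitely many
zeros, make the normal derivative an isomorphism onto $\Lambda^-$. Finally
achieve transversality away from $M^\tau$, where $\tau$ acts freely. The zeros
outside $M^\tau$ now come in pairs.
\end{proof}

\subsection{Weighted spaces}

Let $W_0,W,Y$ be as in Theorem~\ref{ext}. Fix a metric on $Y$ and a metric on
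$\hat W=W\cup([0,\infty)\times Y)$ which is a product on the end. Extend the
coordinate $t$ on the end to a smooth function on $\hat W$. For $\sigma>0$ set
$L^2_{k,\sigma}=e^{-\sigma t}L^2_k$. We always take $\sigma$ smaller than the
least positive eigenvalue of $*d$ on real $1$-forms on $Y$.

A representation $\rho:\pi_1(W_0)\to\U(N)$ determines a Hermitian bundle
$E_\rho\to Y$ with a flat connection $a$. Consider bundles $E\to\hat W$ together
with an identification, over the end, with the pull-back of $E_\rho$. Let
$A_0$ be a connection in $E$ which agrees with $a$ over the end. We retain only
those $E$ for which $\int\tr(F_{A_0}^2)=0$, one from each isomorphism class.

The group $\cG$ of gauge transformations $g$ with $g-1\in L^2_{4,\sigma}$ acts
freely on $A_0+L^2_{3,\sigma}$, and the quotient is a Hilbert manifold (see
\cite{Ta,MMR,Do} for this framework). Let $\cB(\rho)$ be the disjoint union of
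these quotients over all $E$. The self-dual part of the curvature,
\[s_\rho([A])=F_A^+\in L^2_{2,\sigma},\]
is a section of a Hilbert bundle over $\cB(\rho)$. Note that we do not fix the
connection on $\det E$.

Since $\int\tr(F_A^2)=0$, every zero of $s_\rho$ is flat. Parallel transport
from infinity gives an element of $\cG$ after which such a connection equals
$a$ over the end. Taking holonomy therefore identifies $s_\rho\inv(0)$ with
the set of homomorphisms $\pi_1(W)\to\U(N)$ that restrict to $\rho$ on
$\pi_1(Y)$.

This zero set is compact, also when $a$ varies in a compact family. To see
this, let $A_n$ be flat and equal to $a_n$ over the end, where $a_n\to a$.
After passing to a subsequence there are bundle isomorphisms $g_n$ over $W$
such that $g_n(A_n)$ converges. Both $a_n$ and $g_n(a_n)$ converge, so a
subsequence of $g_n|_Y$ converges. Correcting $g_n$ near $Y$, we may take
$g_n|_Y$ independent of $n$, which gives convergence in the quotient.

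\subsection{The index}

Let $A$ be a flat connection in $E$ which agrees with $a$ over the end, and
let $V$ be the flat bundle of skew-Hermitian endomorphisms of $E$. The
derivative of $s_\rho$ at $[A]$ has the same kernel and cokernel as
\[D_A=e^{-2\sigma t}d_A^*e^{2\sigma t}\oplus d_A^+:
L^2_{3,\sigma}(\Lambda^1\otimes V)\to
L^2_{2,\sigma}((\Lambda^0\oplus\Lambda^+)\otimes V).\]
Let $m(a,\sigma)$ be the number of eigenvalues of $*d_a$ on $\Omega^1(Y;V)$ in
the open interval $(0,\sigma)$, counted with multiplicity.

\begin{lemma}\label{index}
If $\sigma$ is not an eigenvalue of $*d_a$ then $D_A$ is Fredholm, and
\[\ind D_A=-m(a,\sigma).\]
\end{lemma}

\begin{proof}
Over the end, $e^{\sigma t}D_Ae^{-\sigma t}$ can be written as
$\partial_t+L$, where
\[L=\begin{pmatrix}\sigma&-d_a^*\\-d_a&*d_a-\sigma\end{pmatrix}
\quad\text{on}\quad\Omega^0(Y;V)\oplus\Omega^1(Y;V).\]
On coclosed $1$-forms $L=*d_a-\sigma$. On $\Omega^0\oplus d_a\Omega^0$ we have
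$L^2=\Delta_a+\sigma^2$, which is invertible. By \cite{LM}, $D_A$ is Fredholm
and $\ind D_A+m(a,\sigma)$ does not depend on $\sigma$. We may therefore
assume $m(a,\sigma)=0$, and must show that the index is zero.

Suppose first that $H^1(W,Y;V)=0$ and that the intersection form on
$H^2(W,Y;V)\cong H_2(W;V)$ is negative definite. We claim that $D_A$ is then
invertible.

An element of the kernel is closed, by Stokes' theorem. It defines a class in
$H^1(W,Y;V)$, so it is the differential of a section in $L^2_{4,\sigma}$. The
gauge condition then forces it to vanish.

The cokernel consists of the closed self-dual forms $\omega$ with
$e^{-\sigma t}\omega\in L^2$. Since $m(a,\sigma)=0$, separation of variables
shows that $\omega$ converges exponentially to a translation invariant form.
This limit is determined by the harmonic representative of $[\omega|_Y]$.
As the intersection form is non-degenerate, $H^2(W;V)\to H^2(Y;V)$ is zero,
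so the limit vanishes. Hence $\omega$ defines a class in $H^2(W,Y;V)$ of
square $\|\omega\|^2_{L^2}$, and $\omega=0$. This proves the claim.

The claim applies to $W_0$ with the flat connection given by $\rho$, because
$H^1(W_0,Y;V)\cong H_3(W_0;V)=0$. It also applies to the untwisted operator
$D$, with $V=\R$, on any definite filling.

Locally $D_A$ is a sum of $N^2$ copies of $D$. The interior terms in the
Atiyah--Patodi--Singer index theorem \cite{APS} therefore cancel in
$\ind D_A-N^2\ind D$, and this number depends only on $Y,a,\sigma$. It is zero
for $W_0$, hence for $W$.
\end{proof}

Thus $s_\rho$ is admissible when $*d_a$ has no eigenvalue in $(0,\sigma]$.

\begin{defn}
The representation $\rho$ is {\em odd for $W$} if $\deg(s_\rho)=1$ for all
sufficiently small $\sigma>0$.
\end{defn}

A section of non-zero degree has a zero. This proves part~(i) of
Theorem~\ref{ext}.

\section{The family of flat limits}\label{sec:family}

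We now prove part~(ii), writing $\theta\in[0,1]$ for the parameter. The path
$\rho_\theta$ gives a smooth path of flat connections in a fixed bundle over
$W_0$. Let $a_\theta$ be their restrictions to $Y$.

The cohomology of $Y$ with coefficients in $a_\theta$ may jump, so eigenvalues
of $*d_{a_\theta}$ may tend to zero. The next lemma says that they can do so
only from below. This is the purpose of total definiteness.

\begin{lemma}\label{gap}
There is a $\sigma_0>0$ such that no $*d_{a_\theta}$ has an eigenvalue in
$(0,\sigma_0]$.
\end{lemma}

\begin{proof}
Fix $\theta_0$ and choose a small $\sigma$ such that $*d_{a_{\theta_0}}$ has no
eigenvalue in $(0,\sigma]$. For $\theta$ near $\theta_0$, $\sigma$ is not an
eigenvalue of $*d_{a_\theta}$. The flat connections $\rho_\theta$ over
$\hat W_0$ then define a continuous family of Fredholm operators of weight
$\sigma$. Their index is constant, so Lemma~\ref{index} with $W=W_0$ gives
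$m(a_\theta,\sigma)=m(a_{\theta_0},\sigma)=0$. Now use the compactness of
$[0,1]$.
\end{proof}

Let $\sigma\le\sigma_0$. The Chern--Simons functional is constant along a path
of flat connections, so the same bundles $E\to\hat W$ occur in
$\cB(\rho_\theta)$ for all $\theta$. Choosing reference connections which depend
smoothly on $\theta$, we obtain a smooth family of Hilbert manifolds
$\cB(\rho_\theta)$ with sections $s_{\rho_\theta}$. These sections are admissible
by Lemmas~\ref{index} and~\ref{gap}, and we have seen that their total zero
set is compact. Hence $\deg(s_{\rho_0})=\deg(s_{\rho_1})$, which proves~(ii).

\section{Reducibles}\label{sec:red}

To prove part~(iii), let $\tau=\diag(1,-1)$, a parallel automorphism of
$E_\rho\oplus E_{\rho'}$. It acts on $\cB(\rho\oplus\rho')$ by changing the
identification over the end, and $s_{\rho\oplus\rho'}$ is equivariant.

A point $[A]$ is fixed precisely when $A$ is preserved by an automorphism $g$
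which is asymptotic to $\tau$. Since $\cG$ acts freely, $g$ is unique and
$g^2=1$. Its eigenbundles split $A$ as a sum of two connections with limits
$\rho$ and $\rho'$. If $A$ is flat then so are both summands. Near the zero
set, the fixed submanifold and the induced section are therefore
\[\cB(\rho)\times\cB(\rho'),\qquad s_\rho\times s_{\rho'}.\]
For small $\sigma$, each of $s_\rho$, $s_{\rho'}$ and $s_{\rho\oplus\rho'}$ has
index~$0$ by Lemma~\ref{index}. Lemma~\ref{smith} now gives
\[\deg(s_{\rho\oplus\rho'})=\deg(s_\rho)\deg(s_{\rho'}),\]
and (iii) follows.

By (iii) it suffices to prove (iv) in rank one. The zeros of the section are
then the characters of $H_1(W,Y;\Z)$, a finite group of odd order. At each of
them $D_A$ is the untwisted operator $D$, which is invertible. The degree is
therefore $1$, and Theorem~\ref{ext} is proved.

\section{Cobordisms of the Poincar\'e sphere}\label{sec:poincare}

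In this section we prove Proposition~\ref{seed}. We use two facts from
instanton Floer theory with rational coefficients.
\begin{itemize}
\item $S$ has two irreducible flat $\SU(2)$ connections. They are
non-degenerate, their holonomies are faithful, and their Floer degrees differ
by $4$ \cite{FS}. Let $\delta$ be the homomorphism on the Floer complex which
counts instantons over $\R\times S$ with one trivial limit. Since $h(S)=1$
\cite{Fr1,Fr2}, $\delta$ is non-zero on one of these two connections. We call
it $\alpha$.
\item If $Z$ is a negative definite cobordism between homology spheres with
$b_1(Z)=0$, then the induced map $Z^*$ on Floer cohomology satisfies
$\delta\circ Z^*=\pm|H_1(Z;\Z)|\,\delta$ \cite{Fr1,Da,NST}.
\end{itemize}
Suppose $Z$ is such a cobordism from $S$ to itself, with $|H_1(Z;\Z)|$ odd.
As $\alpha$ is the only generator in its degree,
$Z^*\alpha=\pm|H_1(Z;\Z)|\,\alpha$. Hence, after a small generic perturbation,
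the $0$-dimensional moduli space $M(Z;\alpha,\alpha)$ has an odd number of
points. By the dimension formula, this is the moduli space of charge zero.

Let $W$ be a definite filling of $Y$ and take
\[Z=C\cup_YW.\]
Since $Y$ is a homology sphere and $\Pi$ is perfect, $Z$ is negative definite
and $H_1(Z)=H_1(W)$ has odd order. We will compute the parity of
$M(Z;\alpha,\alpha)$ by stretching along $Y$.

The representation $\rho$ is irreducible over $Y$, since $\pi_1(Y)\to\Pi$ is
onto. It is also non-degenerate. Indeed, in the exact sequence
\[H^1(W_0;\ad\rho)\to H^1(Y;\ad\rho)\to H^2(W_0,Y;\ad\rho)\to
H^2(W_0;\ad\rho)\]
the first group is zero by assumption, and the last map is injective by total
definiteness.

Since $\pi_1(C)=\Pi$, there is exactly one flat connection $A_C$ over $C$
which restricts to $\alpha$ on the two copies of $S$. Its restriction to $Y$
is $\rho$. We have $H^1(C;\ad\alpha)=0$ because $\Pi$ is finite. The
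intersection form on $H_2(C;\ad\alpha)$ has no positive part, because the
universal cover of $C$ lies in that of $X$, which is negative definite. Thus
$A_C$ is a regular point of a $0$-dimensional moduli space over $C$ with
tubular ends attached.

Let $s'_\rho$ be the section defined like $s_\rho$ but with structure group
$\SU(2)$. As $H_1(W)$ has odd order, each $\U(2)$ extension of $\rho$ over $W$
is uniquely the product of an $\SU(2)$ extension and a character of $H_1(W)$.
For each character, the corresponding part of $s_\rho$ is the product of
$s'_\rho$ with the linear equation for the central part of the connection. The
latter is invertible modulo gauge. Therefore
\begin{equation}\label{su2}
\deg(s_\rho)=|H_1(W;\Z)|\deg(s'_\rho)=\deg(s'_\rho).
\end{equation}

All zeros of $s'_\rho$ are irreducible. In computing its degree we may
therefore take the sections $e_i$ to be holonomy perturbations supported in
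$W$, see \cite{Do,Kr}. These are bounded pointwise, uniformly in the
connection. Fix a small generic parameter $\lambda$. Use the same
perturbation over $\hat W$ and over $Z_T$, the manifold $Z$ with tubular ends
and with a neck $[-T,T]\times Y$. In charge zero, a perturbed instanton
satisfies
\[\|F_A\|^2_{L^2}=2\|F_A^+\|^2_{L^2}\le c|\lambda|^2,\]
where $c$ is independent of $T$.

For small $\lambda$ this excludes bubbling, and by Uhlenbeck's theorem every
solution is locally close to a flat connection. Over $C$ it must be close to
$A_C$. As $\rho$ is isolated among the flat connections over $Y$, the solution
stays close to $\rho$ along the whole neck. Likewise it stays close to its
limit along each tubular end.

It follows that the perturbed moduli space $M(\hat W;\rho)$ lies near the zero
set of $s'_\rho$. It is thus a finite set of regular points, of parity
$\deg(s'_\rho)$. It also follows that, as $T\to\infty$, every sequence of
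solutions over $Z_T$ has a subsequence converging to a pair $(A_C,A)$ with
$[A]\in M(\hat W;\rho)$, and no energy is lost on the neck or the ends. The
gluing theorem for an irreducible non-degenerate limit
\cite[Chapter~4]{Do} now gives a bijection
\[M(Z_T;\alpha,\alpha)\cong\{A_C\}\times M(\hat W;\rho)\qquad(T\gg0)\]
between regular moduli spaces. The left side has odd cardinality, so
$\deg(s'_\rho)=1$. This holds for every small $\sigma$, and
Proposition~\ref{seed} follows from \eqref{su2}.

\section{The group}\label{sec:group}

\subsection{Commutation relations}

Call a word in the generators of a finitely presented group {\em visible} if
its image in some finite quotient is non-trivial. We use the following theorem
of Slobodskoi \cite{Sl}; see also \cite{Kh} and \cite[Section~2]{BW}.

\begin{prop}[Slobodskoi]\label{slob}
There is a finitely presented group $Q$ such that no recursive set of words
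contains all the words that are trivial in $Q$ and none of the visible ones.
\end{prop}

We may assume that each generator of $Q$ has square~$1$. To arrange this,
replace each generator by a product of two new ones, and add the squares of
the new generators as relators. Trivial words remain trivial. Visible words
remain visible, because every permutation of a finite set is a product of two
permutations of square~$1$.

Write $Q=\langle x_1,\dots,x_n\mid R\rangle$. Let $\Gamma$ be the group with
generators $x_1,\dots,x_n$, $y_1,\dots,y_n$, $q$ and relators
\[[x_i,y_j],\qquad[q,x_iy_i],\qquad[q,r(x)]\quad(r\in R).\]
Thus $q$ centralizes Mihailova's subgroup \cite{Mi} of a product of two free
groups. Note that every relator is a commutator.

Suppose a matrix $U_z\in\U(N)$ is given for each generator $z$ of $\Gamma$. We
call this tuple {\em good} if both $z\mapsto U_z$ and $z\mapsto U_z\inv$
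define representations of $\Gamma$.

\begin{lemma}\label{mihailova}
Let $u$ be a word in $x_1,\dots,x_n$.
\begin{description}
\item[(i)] If $u=1$ in $Q$ then $[q,u]=1$ in $\Gamma$.
\item[(ii)] If $u$ is visible then, for some $N$, a piecewise smooth path of
good tuples leads from the trivial tuple to one on which $[q,u]\neq1$.
\end{description}
\end{lemma}

\begin{proof}
(i) The word $u$ is freely equal to a product of words
$v(x)r(x)^{\pm1}v(x)\inv$ with $r\in R$. As the $y_i$ commute with the $x_j$,
we may replace $v(x)$ here by $v(x_1y_1,\dots,x_ny_n)$. Every factor then
commutes with $q$.

(ii) Choose a permutation representation $\pi$ of $Q$ on $\C^d$ with
$\pi(u)\neq1$, and work in $\C^N=\C^d\otimes\C^d$. First keep $q=1$ and set
\[x_i=P_i(\theta)\otimes1,\qquad y_i=1\otimes P_i(\theta),\]
where $P_i(\theta)$ is a smooth path in $\U(d)$ from $1$ to $\pi(x_i)$. These
tuples are good.

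At the end of this path the vector $v=\sum_ke_k\otimes e_k$ is fixed by each
$x_iy_i$, and each $r(x)$ acts as the identity. Now keep $x_i,y_i$ fixed, and
let $q$ act as $e^{i\theta}$ on $v$ and as $1$ on $v^\perp$, for
$0\le\theta\le\pi$. These tuples are good because $x_i^2=y_i^2=1$. The
vector $(\pi(u)\otimes1)v$ is not a multiple of $v$, so at the end of the
second path $q$ does not commute with $u$.
\end{proof}

\subsection{A perfect group}

We use the presentation
\[\Pi=\langle a,b\mid r_1,r_2\rangle,\qquad
r_1(a,b)=a^3(ab)^{-2},\quad r_2(a,b)=b^5(ab)^{-2}.\]
Its matrix of exponent sums has determinant $-1$, and $ab$ has order~$4$.

Let $F_0$ be the free group on $a_1,b_1,a_2,b_2$, mapping onto $\Pi*\Pi$ in the
obvious way. Let $p_1,p_2:\Pi*\Pi\to\Pi$ be the projections onto the two
factors, and let $p_0$ be the homomorphism which is the identity on both.
Since $\Pi$ is perfect, we can choose $\bar a,\bar b\in F_0$ which are
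products of commutators $[v(a_1,b_1),v'(a_2,b_2)]^{\pm1}$ and satisfy
\[p_0(\bar a)=a,\qquad p_0(\bar b)=b.\]
Both $\bar a$ and $\bar b$ are killed by $p_1$ and by $p_2$.

Let $F$ be the free group obtained from $F_0$ by adding two generators
$c_z,d_z$ for each generator $z$ of $\Gamma$. Let $K$ be the kernel of the map
$F\to F_0$ which kills the new generators. Set
\[\hat z=(c_z\bar a\,d_z\bar b)(\bar a\bar b)\inv\in K.\]
For a word $w$ in the generators of $\Gamma$, let $\hat w$ be the result of
substituting $\hat z$ for each $z$. We define $G$ to be the quotient of $F$ by
three types of relators:
\begin{description}
\item[(A)] $r_k(a_i,b_i)$, for $i,k\in\{1,2\}$;
\item[(B)] $r_k(c_z\bar a,d_z\bar b)\,r_k(\bar a,\bar b)\inv$, for
$k\in\{1,2\}$ and each generator $z$ of $\Gamma$;
\item[(C)] $\hat w$, for each relator $w$ of $\Gamma$.
\end{description}
The relators of types (A) and (B) have a square, unimodular matrix of
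exponent sums, so $G$ is perfect. Those of type (B) lie in $K$, and those of
type (C) lie in $[K,K]$. Killing all $c_z,d_z$ therefore defines a surjection
$G\to\Pi*\Pi$. We keep the notation $p_i$ for the composite maps $G\to\Pi$,
and set
\[\alpha_i=\alpha\circ p_i\qquad(i=0,1,2).\]
The rule $z\mapsto\hat z$ defines a homomorphism $\Gamma\to G$. Let
$w_u\in G$ be the image of $[q,u]$.

\begin{lemma}\label{rigid}
$H^1(G;\ad\alpha_i)=0$ for $i=1,2$.
\end{lemma}

\begin{proof}
Let $\beta$ be a cocycle. Since $\Pi$ is finite, we may subtract a coboundary
so that $\beta(a_i)=\beta(b_i)=0$. The other copy of $\Pi$ acts trivially, so
on it $\beta$ is a homomorphism to $\R^3$, hence zero. In particular
$\beta(\bar a)=\beta(\bar b)=0$.

The elements $\bar a,\bar b,c_z,d_z$ all act trivially. The relators of type
(B) therefore give
\[\beta(c_z)-2\beta(d_z)=0,\qquad-2\beta(c_z)+3\beta(d_z)=0,\]
and $\beta=0$.
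\end{proof}

\begin{lemma}\label{paths}
\begin{description}
\item[(i)] $\alpha_1\oplus\alpha_2$ and $\alpha_0\oplus1\oplus1$ are joined by
a smooth path of representations of $G$.
\item[(ii)] If $u$ is visible then, for some $N$, $\alpha_0^{\oplus N}$ is
joined by a piecewise smooth path to a representation $\rho$ of $G$ with
$\rho(w_u)\neq1$.
\end{description}
\end{lemma}

\begin{proof}
(i) Let the first factor of $\Pi*\Pi$ act on $\C^2\oplus\C^2$ by
$\alpha\oplus1\oplus1$, and the second by the conjugate of this representation
by $g\in\U(4)$. Move $g$ from the matrix which interchanges the two summands
to the identity.

(ii) Choose an orthonormal basis for $\C^2$ in which
$\alpha(ab)=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Given
a good tuple $(U_z)$, set $g_z=\diag(U_z,1)$, acting on
$\C^2\otimes\C^N=\C^N\oplus\C^N$. Define a representation $\rho$ of $F$ by
$\rho=\alpha_0\otimes1$ on $F_0$ and
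\[\rho(c_z\bar a)=g_z(\alpha(a)\otimes1)g_z\inv,\qquad
\rho(d_z\bar b)=g_z(\alpha(b)\otimes1)g_z\inv.\]
This kills the relators of types (A) and (B). With $J=\alpha(ab)\otimes1$ we
have
\[\rho(\hat z)=g_zJg_z\inv J\inv=\diag(U_z,U_z\inv).\]
As the tuple is good, $\rho$ kills the relators of type (C) as well. The
trivial tuple gives $\alpha_0^{\oplus N}$. Now apply
Lemma~\ref{mihailova}~(ii).
\end{proof}

\section{The $4$-manifold}\label{sec:manifold}

\begin{prop}\label{model}
There is a totally definite manifold $W_0$ with $\pi_1(W_0)=G$ whose boundary
is an integral homology sphere. For $i=1,2$ it embeds in a blow-up of
$[0,1]\times S$ in such a way that the hypotheses of Proposition~\ref{seed}
hold with $\phi=p_i$.
\end{prop}

\begin{proof}
Let $H$ and $H_0$ be the $4$-dimensional $1$-handlebodies with fundamental
groups $F$ and $F_0$. We regard $H_0$ as obtained from $H$ by attaching
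$2$-handles which cancel the $1$-handles $c_z,d_z$. In a Kirby diagram this
amounts to erasing the corresponding dotted circles, and a link drawn in the
diagram is a link both in $\partial H$ and in $\partial H_0$.

We attach one $2$-handle to $H$ for each relator of $G$. As explained in
Appendix~\ref{app}, there is a single matrix $A$ over $\Z[F]$, indexed by the
$2$-handles, which computes all the twisted intersection forms.

\medskip\noindent{\em Handles of type (C).}
Let $\ell$ be the number of these relators, and represent them by a link in
$\partial H$. Its components are null-homotopic in $\partial H_0$. After
crossing changes along arcs which miss the dotted circles, it becomes an
unlink in $\partial H_0$. Give each component the framing $-1$ in
$\partial H_0$, and let $A'$ be the matrix of this framed link.

Since the relators lie in $[K,K]$, the corresponding $2$-cells are cycles with
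$\Z[F_0]$ coefficients. After the dotted circles are erased they represent
the exceptional spheres in $H_0\#\ell\cpb$. Hence $A'$ maps to minus the
identity matrix under $\Z[F]\to\Z[F_0]$. Each entry of $A'+1$ is therefore a
sum of terms $\pm f(1-g)$ with $f\in F$ and $g\in K$.

Let $m$ be the total number of these terms. Suppose the $\nu$'th term involves
$g_\nu\in K$ and lies in column $j_\nu$. For every representation $V$ of $F$
and every $\xi\in V^\ell$,
\begin{align*}
\mathrm{Re}\langle A'\xi,\xi\rangle
&\le-|\xi|^2+\sum_\nu|(1-g_\nu)\xi_{j_\nu}|\,|\xi|\\
&\le-\tfrac12|\xi|^2+m\sum_\nu|(1-g_\nu)\xi_{j_\nu}|^2.
\end{align*}
By Lemma~\ref{clasp} we can subtract $2-g_\nu-g_\nu\inv$ from the $j_\nu$'th
diagonal entry, changing neither the relators nor the framed link in
$\partial H_0$. This lowers the quadratic form by
$|(1-g_\nu)\xi_{j_\nu}|^2$. After doing so $m$ times for each $\nu$ we have
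\begin{equation}\label{coercive}
\mathrm{Re}\langle A'\xi,\xi\rangle\le-\tfrac12|\xi|^2
\end{equation}
in every representation.

\medskip\noindent{\em Handles of types (A) and (B).}
Add components representing these relators in any way. Choose reference
framings for them, and lower each by a large integer $n$. Let $W_0$ be the
result of attaching all the $2$-handles to $H$.

The matrix $A$ has $A'$ as one diagonal block. The other diagonal block is
$-n$ plus a matrix independent of $n$, and the off-diagonal blocks are
independent of $n$. The operator norm of a fixed matrix over $\Z[F]$ is
bounded uniformly over all unitary representations. By \eqref{coercive}, $W_0$
is therefore totally definite when $n$ is large.

We have $H_1(W_0;\Z)=0$. The handles of type (C) form a basis for
$H_2(W_0;\Z)$ in which the intersection form is minus the identity. Hence
$\partial W_0$ is an integral homology sphere.

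\medskip\noindent{\em The embeddings.}
Let $W_1\supset W_0$ be the result of attaching the same $2$-handles to $H_0$.
Blowing down the unlink gives $W_1=W_2\#\ell\cpb$. Here $W_2$ is $H_0$ with
$2$-handles attached along a link that does not depend on $n$, with framings
of the form $(\text{constant})-n$. Each component represents an element of
$F_0$ which is trivial in $\Pi*\Pi$.

Fix $i\in\{1,2\}$. Embed $H_0$ in the interior of $[0,1]\times S$, preserving
orientation, so that the induced map $F_0\to\Pi$ is $p_i$. The complement has
fundamental group $\Pi$, so the attaching circles of $W_2$ bound immersed
disks in it. Blow up all the double points, of either sign, to make the disks
embedded and disjoint. Their neighbourhoods are $2$-handles attached to
$H_0$.

Blowing up a further point on one of the disks lowers the framing of its
handle by one. For large $n$ we can therefore reach the framings of $W_2$,
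using at least one such point on each disk. Blowing up $\ell$ more points
inside $W_2$ gives an embedding of $W_1$ in a blow-up $X$ of $[0,1]\times S$.

Each disk meets some exceptional sphere exactly once, and that sphere misses
the other disks. The meridians of the disks are thus null-homotopic in
$X\setminus W_1$, and $\pi_1(X\setminus W_1)\to\pi_1(X)$ is an isomorphism.
The closure $C$ of $X\setminus W_0$ is obtained from that of $X\setminus W_1$
by adding $2$-handles, dual to the cancelling ones. So
$\pi_1(X\setminus W_1)\to\pi_1(C)$ is onto, and $\pi_1(C)\to\pi_1(X)$ is an
isomorphism too.

By construction the map $\pi_1(W_0)\to\pi_1(X)$ is $p_i$, which is onto.
Finally $H^1(W_0;\ad\alpha_i)=0$ by Lemma~\ref{rigid}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $W_0$ be as in Proposition~\ref{model} and set $Y=\partial W_0$. Fix based
polygonal loops in $Y$ which map to the generators of $G$. Given a word $u$ in
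the generators of $Q$, concatenate these loops according to the word $w_u$ and
perturb the result to a knot $\gamma_u$. This can be done algorithmically.

Suppose $u=1$ in $Q$. By Lemma~\ref{mihailova}~(i), $w_u=1$, so $\gamma_u$
bounds a generically immersed disk in $W_0$. Blowing up the double points
gives an embedded disk in some $W_0\#k\cpb$. This is a definite filling of $Y$
with $H_1=0$.

Suppose $u$ is visible, and let $W$ be any definite filling of $Y$. By
Propositions~\ref{seed} and~\ref{model}, $\alpha_1$ and $\alpha_2$ are odd for
$W$. Parts (ii) and (iii) of Theorem~\ref{ext}, together with
Lemma~\ref{paths}, show successively that
\[\alpha_1\oplus\alpha_2,\qquad\alpha_0\oplus1\oplus1,\qquad\alpha_0,\qquad
\alpha_0^{\oplus N},\qquad\rho\]
are odd, where $\rho(w_u)\neq1$. By part~(i), $\rho$ extends from $\pi_1(Y)$
to $\pi_1(W)$. Hence $\gamma_u$ is not null-homotopic in $W$, and bounds no
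disk there.

The set of words $u$ for which $\gamma_u$ bounds a disk in some definite
filling thus contains all trivial words and no visible ones. By
Proposition~\ref{slob} it is not recursive. The same reasoning applies if only
fillings with $H_1(W;\Z)=0$ are admitted.\qed

\appendix

\section{Twisted intersection forms of $2$-handlebodies}\label{app}

This appendix records the standard description of equivariant intersection
numbers in the form used in Section~\ref{sec:manifold}.

Let $H$ be a $1$-handlebody with fundamental group $F$, and let $W_0$ be
obtained by attaching $2$-handles along a framed link $L_1,\dots,L_k$. Choose
two disjoint parallel graphs in $H$ onto each of which $H$ deformation
retracts. Extend the core of each $2$-handle by an annulus, mapped into $H$,
which joins $L_j$ to a loop in the first graph. Do the same with a parallel
copy of the core and the second graph. This gives two maps of the same
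$2$-complex to $W_0$, which are homotopic homotopy equivalences.

In general position their images meet only at finitely many points, interior
to $2$-cells and lying in $H$. After paths from the base-point to the annuli
have been chosen, each intersection point has a sign and an element of $F$.
Summing over the points where the $i$'th cell of one complex meets the $j$'th
cell of the other gives $A_{ij}\in\Z[F]$.

For a representation $V$ of $\pi_1(W_0)$, the group $H_2(W_0;V)$ is the space
of cycles in $V^k$. The intersection form is the restriction of
$\xi\mapsto\langle A\xi,\xi\rangle$ to this space. The same matrix computes
the form with coefficients in the group ring of any quotient of $\pi_1(W_0)$.
The matrix of a sublink is the corresponding submatrix.

If the framing of $L_j$ is lowered by one, the new parallel copy is homotopic
to the old one by a homotopy which crosses $L_j$ once. Inserting this homotopy
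in a collar of $\partial H$ subtracts $1$ from $A_{jj}$ and changes no other
entry.

Now let $H\subset H_0$ and $K=\ker(F\to F_0)$ be as in
Section~\ref{sec:manifold}.

\begin{lemma}\label{clasp}
For any $j$ and any $g\in K$ one can change the framed knot $L_j$, within its
homotopy class in $\partial H$, so that the framed isotopy class of the link in
$\partial H_0$ is unchanged, $A_{jj}$ is replaced by $A_{jj}-(2-g-g\inv)$, and
the other entries of $A$ are unchanged.
\end{lemma}

\begin{proof}
Take a short arc in the complement of the link, with both ends on $L_j$ and
parallel to a subarc of $L_j$. Isotope it in $\partial H_0$, keeping its ends
fixed and avoiding the link. Each time it crosses one of the erased dotted
circles, the loop it forms with the subarc is multiplied by a conjugate of the
corresponding generator or its inverse. Any such conjugate can be produced, so
we may arrange that this loop represents $g$ in $\partial H$.

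Push a finger of $L_j$ along the arc and clasp it with $L_j$ at the far end.
This is a homotopy of $L_j$ in $\partial H$ with a single crossing change,
whose sign we may choose. In $\partial H_0$ the arc is trivial. There, for a
suitable twisting of the finger, the operation is connected sum with an
untwisted double of the unknot, and does not change the link. Give the new
knot the same framing in $\partial H_0$ as the old one.

Insert the trace of the homotopy, and that of a parallel copy, in a collar of
$\partial H$. The crossing change produces two intersection points of the same
sign $\varepsilon$, with group elements $g$ and $g\inv$. Restoring the framing
adds an integer to $A_{jj}$. The sum of all the new signs is the change in the
framing as measured in $\partial H_0$, which is zero. So $A_{jj}$ changes by
$\varepsilon(g+g\inv-2)$, and we take $\varepsilon=1$.
\end{proof}

\end{document}
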